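# Non-topological Chern–Simons vortices for every simple gauge group and every vortex configuration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the relativistic non-Abelian self-dual Chern–Simons–Higgs system in the plane has non-topological solutions for every simple Lie algebra and every configuration of vortex points. When vortices are present, we prove a priori bounds for all fluxes outside a null set and compute the Leray–Schauder degree. Up to sign, it is an explicit alternating sum over the Weyl group.

## 1. Introduction

Let $K$ be the $n\times n$ Cartan matrix of a simple Lie algebra. The self-dual equations of the Chern–Simons–Higgs model of Kao–Lee and Dunne reduce (see [Y]) to

$$\Delta u_i+\sum_jK_{ij}e^{u_j}\Big(1-\sum_kK_{jk}e^{u_k}\Big)=4\pi\sum_{s=1}^{N_i}\delta_{p_{is}}\quad\text{in }\mathbb R^2=\mathbb C,\qquad 1\le i\le n. \tag{1}$$

The vortex points $p_{is}$ need not be distinct. Yang [Y] constructed topological solutions for all data in 1997. A long-standing problem is to find *non-topological* solutions, with

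$$u_i(z)=-2\beta_i\log|z|+O(1)\quad(|z|\to\infty),\qquad \beta_i>1, \tag{2}$$

and to determine which $\beta$ occur.

### Previous results

* **Rank one.** After [SY, CI, CFL], Choe, Kim and Lin [CKL1] obtained every $\beta>N+2$ outside an explicit finite set, for arbitrary vortex points.
* **Rank two, all vortices at one point.** For $A_2$, Choe, Kim and Lin [CKL2] found radial solutions in the region
$$S_N:\quad\begin{cases}-2N_1-N_2-3<\beta_2-\beta_1<N_1+2N_2+3,\\ 2\beta_1+\beta_2>N_1+2N_2+6,\quad \beta_1+2\beta_2>2N_1+N_2+6.\end{cases}$$
For $B_2$, Chen and Lin [CL1] obtained the quadrant $\beta_1>N_1+N_2+3$, $\beta_2>2N_1+N_2+4$. These results do not cover $G_2$; see [CL2].
* **Rank two, distinct vortices.** Ao, Lin and Wei [ALW1, ALW2] found solutions with $\beta$ near a single point, by perturbing the Toda system. They assume either that $N_2\sum p_{1s}=N_1\sum p_{2s}$, or that $N_1,N_2>1$ and $|N_1-N_2|\ne1$. Kuo, Lee and Lin [KLL] posed the problem of prescribing $\beta$ for $A_2$ with arbitrary vortex points, and proposed to attack it by degree theory. Under a nondegeneracy hypothesis they constructed solutions with $\beta$ near one edge of $S_N$.

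In rank at least three we know of no existence result, apart from special data for which (1) reduces to lower rank.

### Results

For $x\in\mathbb R^n$ put $\alpha_i(x)=(Kx)_i$. Choose $d_i>0$ so that $(d_iK_{ij})$ is symmetric. Then $\langle x,y\rangle=\sum d_ix_i\alpha_i(y)$ is a scalar product, with norm $\|\cdot\|$. Let $b_i$ be the standard basis, and $\mathbb R^J$ the span of $\{b_i:i\in J\}$. The Weyl group $W$ is generated by the orthogonal reflections $\sigma_i x=x-\alpha_i(x)b_i$, and $w_0$ is its longest element.

Inequalities between vectors are coordinatewise. Recall that $K_{ij}\le0$ for $i\neq j$, that the Dynkin diagram is connected, and that each principal submatrix $K_J$ has an inverse with nonnegative entries.

Define $H^0,H\in\mathbb R^n$ by $\alpha_i(H^0)=1$ and $\alpha_i(H)=N_i+1$. The *flux* of a solution of (1)–(2) is the vector $m$ given by $\beta_i=\alpha_i(m)-N_i$. It lies in

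$$\mathcal A=\{m:\ \alpha_i(m)>N_i+1\text{ for all }i\}\subset(0,\infty)^n.$$

Put $w\star m=H-w(H-m)$, and call the finitely many hyperplanes $(w\star m)_i=0$ *walls*. Define

$$D(m)=\sum_{w\in W:\ w\star m>0}\det w. \tag{3}$$

**Theorem 1.** Fix $K$ and $N=(N_1,\dots,N_n)$.

**(a)** Suppose that all vortex points are at the origin, or that $N=0$. If $m\in\mathcal A$ lies on no wall and $D(m)\ne0$, then (1)–(2) has a radial solution with flux $m$.

**(b)** Suppose $N\neq0$. There is a countable union $\mathcal E$ of real algebraic hypersurfaces, depending only on $K$ and $N$, with the following property. For every $m\in\mathcal A\setminus\mathcal E$ and **every** configuration of vortex points, the set of solutions with flux $m$ is compact, and its Leray–Schauder degree (defined in §5) is $\pm D(m)$. If $D(m)\ne0$, then $m$ and all nearby fluxes are attained.

**Corollary 2.** Let $M=H-w_0H$. Then $|D|=1$ on the nonempty open polyhedron

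$$\mathcal P=\{m:\ 0<m_i-M_i<\beta_i-1\text{ for all }i\}\subset\mathcal A,$$

which meets no wall. Moreover, the open set of $m\in\mathcal A$ off the walls with $D(m)\neq0$ is unbounded. Hence, for every simple Lie algebra and all vortex data, (1) has non-topological solutions. Almost every flux in $\mathcal P$ occurs, and arbitrarily large fluxes occur.

For $A_2$, the polyhedron $\mathcal P$ is exactly $S_N$. So the radial theorem of [CKL2] holds for arbitrary vortex points, up to a null set of fluxes. For $B_2$, formula (3) gives $|D|=1$ on the quadrant of [CL1], and $\mathcal P$ is an additional region. The restrictions of [ALW1, ALW2] are removed. To our knowledge, even (a) is new for $G_2$ and in rank at least three. We make no existence claim when $D(m)=0$, or for $m\in\mathcal E$ in (b).

### Method

Our approach has features in common with the one by which Han and Tarantello [HT] found the flux range of radial vortices in an ABJM system. They rescale so that only a selected exponential term survives and the system degenerates to a solvable one. They read off the limiting flux from that degeneration, and fill the range by continuity in the Cauchy data.

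In (1), different exponentials dominate at different scales and around different centres. In §3 we record all these scalings at once on a tree, and show that they can occur only for a null set of fluxes. In §4 we carry out a degree computation on an orthant of Cauchy data, whose faces are the degenerate systems. Collapsing the vortices to reduce the degree to a radial one follows [CKL1].

## 2. Preliminary estimates

Put $q_i=\prod_s(z-p_{is})$ and $u_i=\log|q_i|^2-\alpha_i(U)$. Then (1) becomes the following system for a smooth map $U:\mathbb C\to\mathbb R^n$:

$$\Delta U=\kappa,\qquad \kappa_i=\rho_i\big(1-\alpha_i(\rho)\big),\qquad \rho_i=e^{u_i}=|q_i|^2e^{-\alpha_i(U)}. \tag{4}$$

Condition (2) says that $U=2m\log|z|+O(1)$. By Liouville's theorem, such a solution satisfies

$$U(z)=c+\frac1{2\pi}\int\log|z-\zeta|\,\kappa(\zeta)\,d\zeta,\qquad\int\kappa=4\pi m \tag{5}$$

for some $c\in\mathbb R^n$. We write $f=\sum\rho_i$ and note that

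$$\sum d_i\rho_i=\langle H^0,\kappa\rangle+\|\rho\|^2. \tag{6}$$

**Lemma 3.** Let $U$ solve (4) with arbitrary polynomials $q_i$, possibly zero, and suppose $\rho\to0$ at infinity. Then $f\le C(K)$. In particular $|\kappa_i|\le C(K)\rho_i$.

*Proof.* Suppose that $\Lambda_k=\max_{i,z}\rho_i^k(z)\to\infty$ along a sequence of solutions, the maximum being attained at $z_k$. The functions $v_i^k(z)=u_i^k(z_k+z/\Lambda_k)-\log\Lambda_k$ are nonpositive and satisfy

$$\Delta v_i^k\ge\sum_jK_{ij}e^{v_j^k}\big(\alpha_j(e^{v^k})-\Lambda_k^{-1}\big)\ge-C.$$

Apply the compactness theorem for subharmonic functions [Hö, Theorem 4.1.9] to $v_i^k+C|z|^2$. Along a subsequence, each $v_i^k$ either tends to $-\infty$ locally uniformly, or converges in $L^1_{loc}$ and a.e. to some $v_i$. The set $J$ of indices of the second kind is nonempty, because $\max_iv_i^k(0)=0$.

Put $\tilde\rho_j=e^{v_j}$ for $j\in J$, and $\tilde\rho_j=0$ otherwise. Choose $t_i\ge0$ with $\sum_{i\in J}t_iK_{ij}=d_j$ for $j\in J$. Then $v=\sum_Jt_iv_i\le0$ and $\Delta v\ge\|\tilde\rho\|^2>0$. This is impossible, since a subharmonic function on $\mathbb C$ that is bounded above is constant. ∎

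It follows that $\Delta f\ge-Cf^2$. Heinz's mean value inequality [MS, §4.3] therefore gives $\varepsilon_0=\varepsilon_0(K)>0$ such that

$$\int_{B(z,r)}f\le\varepsilon_0\quad\Longrightarrow\quad f(z)\le Cr^{-2}. \tag{7}$$

We next derive a Pohozaev identity for solutions with flux $m$. The function

$$V=\sum d_i\rho_i-\tfrac12\|\rho\|^2=\langle H^0,\kappa\rangle+\tfrac12\|\rho\|^2$$

satisfies $\nabla V=\sum d_i\kappa_i\nabla u_i$. Multiply by a smooth compactly supported vector field $Z$, integrate, insert (5) and symmetrize. This gives

$$\begin{aligned}\int V\operatorname{div}Z={}&\frac1{4\pi}\iint\frac{(Z(z)-Z(\zeta))\cdot(z-\zeta)}{|z-\zeta|^2}\langle\kappa(z),\kappa(\zeta)\rangle\\&-2\sum_{i,s}d_i\int\kappa_i\frac{Z\cdot(z-p_{is})}{|z-p_{is}|^2}.\end{aligned} \tag{8}$$

By a cutoff and dominated convergence we may take $Z=z$. The result is

$$\|H-m\|^2-\|H\|^2=\frac1{4\pi}\int\|\rho\|^2+\Theta,\qquad\Theta=\frac1{2\pi}\sum_{i,s}d_i\int\kappa_i\frac{p_{is}\cdot(z-p_{is})}{|z-p_{is}|^2}. \tag{9}$$

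**Lemma 4.** If $m$ and the vortex points stay in bounded sets, then $\int f$ and $\Theta$ stay bounded.

*Proof.* Since $f\le C$, we have $|\Theta|\le C(\int f)^{1/2}$. Then (6) and (9) give $\int f\le C+C(\int f)^{1/2}$. ∎

## 3. Compactness for almost every flux

Put $\lambda(z)=\log(1+|z|^2)$.

**Proposition 5.** Let $N\ne0$. There is a countable union $\mathcal E_0$ of real algebraic hypersurfaces, depending only on $K$ and $N$, with the following property. Let $U^k$ be solutions with fluxes $m^k\to m\in\mathcal A\setminus\mathcal E_0$, and with vortex points in a fixed disc $B_R$. Then $U^k-m^k\lambda$ is uniformly bounded.

*Proof.* Suppose that $m^k\to m\in\mathcal A$ and $\sup\|U^k-m^k\lambda\|\to\infty$. We show that $m$ lies in a set $\mathcal E_0$ defined in Step 8. We pass to subsequences freely and often omit $k$. Constants are independent of $k$.

**Step 1. The outer scale.** Fix a small $\varepsilon\in(0,\varepsilon_0]$, depending on $m$, and define $R_k$ by

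$$\int_{|z|>R_k}f=\varepsilon. \tag{10}$$

By Lemma 3, $\int\rho_i\ge m_i^k/C(K)$. So for small $\varepsilon$, each $\int_{B_{R_k}}\rho_i$ is bounded away from zero. As $f\le C$, so is $R_k$.

By (7), $f\le C|z|^{-2}$ for $|z|\ge2R_k$. Hence (5) gives $|\nabla U|\le C/|z|$ for $|z|\ge4R_k$. Thus $u_i$ has bounded oscillation on each circle $|z|=r\ge4(R_k+R)$. Its mean $\bar u_i(r)$ on such a circle satisfies

$$r\bar u_i'=-2\beta_i^k+O(\varepsilon)\le-2-\theta$$

for a fixed $\theta>0$, if $\varepsilon$ is small and $k$ is large. Therefore

$$f(z)\le CR_k^{\theta}|z|^{-2-\theta}\qquad(|z|\ge2R_k). \tag{11}$$

By (5), (11) and Lemmas 3 and 4, we have $\|U-c\|\le C\log(2+R_k)$ on $B_{R_k}$. Since $\int_{B_{R_k}}|q_i|^2e^{-\alpha_i(U)}$ lies between two positive constants for each $i$, it follows that

$$\|c^k\|\le C\log(2+R_k).$$

If $R_k$ were bounded, (5) and (11) would bound $U^k-m^k\lambda$. So we may assume that

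$$\ell_k:=\log R_k\to\infty,\qquad c^k/(2\ell_k)\to\gamma\in\mathbb R^n.$$

**Step 2. The centres.** Define $r(z)$ by $\int_{B(z,r(z))}f=\varepsilon_0$. It exists by (7), and it is bounded below by Lemma 3. Choose discs $B(z,r(z))$ successively, each disjoint from the earlier ones and with radius at most twice the infimum of the available radii. By Lemma 4, this stops after boundedly many steps.

Every disc $B(z,r(z))$ meets a chosen disc, and the first one it meets has radius at most $2r(z)$. So $z$ lies within $3r(z)$ of a chosen centre. Now use (7). Add the origin as a centre, and discard the centres outside $B_{4R_k}$, which (11) allows. We obtain points $z_1=0,z_2,\dots,z_l$, with $l$ independent of $k$, such that

$$f\le C\delta^{-2},\qquad\delta(z)=1+\min_a|z-z_a|. \tag{12}$$

**Step 3. The tree of scales.** Let $h_{ab}=\lim\ell_k^{-1}\log(1+|z_a-z_b|)\in[0,1]$. Then $h_{ac}\le\max(h_{ab},h_{bc})$. Take $l$ copies of $[0,\infty)$, and identify copies $a$ and $b$ along $[h_{ab},\infty)$. This gives a tree $T$ with a height function $h$.

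Its *leaves* are the points of height $0$. The first copy is the *spine*, and its leaf is $o$. Write $y\vee y'$ for the lowest point at or above both $y$ and $y'$. Write $T_y$ for the set of points at or below $y$.

Let $\pi_k(z)\in T$ be the point of height $\ell_k^{-1}\log\delta(z)$ on the copy of the first centre nearest to $z$. If $z_a$ and $z_b$ are nearest to $z$ and $\zeta$, the triangle inequality shows that $|z-\zeta|+\delta(z)$ is comparable to $\max(\delta(z),\delta(\zeta),1+|z_a-z_b|)$. Hence, uniformly in $z$ and $\zeta$,

$$\begin{aligned}\ell_k^{-1}\log(|z-\zeta|+\delta(z))&=h(\pi_kz\vee\pi_k\zeta)+o(1),\\ \ell_k^{-1}\log(1+|z|)&=h(\pi_kz\vee o)+o(1).\end{aligned} \tag{13}$$

Push forward by $\pi_k$ the measures with densities $\kappa/4\pi$, $\rho/4\pi$ and $\|\rho\|^2/4\pi$. Call the weak limits $\nu$, $\hat\nu$ and $Q$. By (11) they are supported in $\{h\le1\}$, and the convergence holds against continuous functions of linear growth. In particular $\nu(T)=m$.

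We have $|\nu_i|\le C\hat\nu_i$. By (12), $\nu=\hat\nu\ge0$ on $\{h>0\}$, and $Q$ is carried by the leaves. By (10) and (13), $\hat\nu$ charges the set $\{h(y\vee o)\ge1\}$. So

$$\hat\nu\text{ is not concentrated at }o. \tag{14}$$

**Step 4. The limit profile.** Define Lipschitz maps $T\to\mathbb R^n$ by

$$g(y)=h(y)H^0+h(y\vee o)(H-H^0),\qquad\varphi(y)=g(y)-\gamma-\int_Th(y\vee y')\,d\nu(y').$$

Replacing $|z-\zeta|$ by $|z-\zeta|+\delta(z)$ in (5) changes the integral by $O(1)$. Indeed, $f\le C\delta(z)^{-2}$ on $B(z,\delta(z)/2)$, and $\int f\le C$. So (13) gives

$$\frac{\log\big(\delta(z)^2\rho_i(z)\big)}{2\ell_k}\le\alpha_i\big(\varphi(\pi_kz)\big)+o(1),$$

uniformly for $\pi_kz$ in bounded sets, with equality when $|z|\ge2R+1$.

Suppose $y$ lies on copy $a$ and has height $h\notin\{h_{bc}\}$. Then points $z$ with $|z-z_a|=e^{h\ell_k}$ satisfy $|z|\to\infty$ and $\pi_kz\to y$. Such $y$ are dense, so (12) gives $\alpha_i(\varphi)\le0$ on $T$.

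On the preimage of a bounded open set where $\alpha_i(\varphi)<-\eta<0$, we have $\rho_i\le e^{-\eta\ell_k}\delta^{-2}$, while $\int\delta^{-2}=O(\ell_k)$. We conclude that

$$\alpha_i(\varphi)\le0,\qquad\hat\nu_i\text{ and }\nu_i\text{ are supported in }\{\alpha_i(\varphi)=0\}. \tag{15}$$

Put $H_y=H$ on the spine and $H_y=H^0$ off it. Differentiating with respect to height gives

$$\varphi'(y)=H_y-\nu(T_y)\quad\text{a.e.} \tag{16}$$

**Step 5. A conservation law.** Let $\Theta_\infty=\lim\Theta^k$. We claim that, for a.e. $y$,

$$B(y):=\|\nu(T_y)\|^2-2\langle H_y,\nu(T_y)\rangle=Q(T_y)+\Theta_\infty\mathbf 1_{\{o\in T_y\}}. \tag{17}$$

Take $y$ on copy $a$, of height $h\notin\{h_{bc}\}$, and not an atom of $\hat\nu$. Choose $a=1$ if $y$ is on the spine. Put $r=e^{h\ell_k}$ and use (8) with $Z=(z-z_a)\chi(|z-z_a|/r)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

Fix $\Lambda>2$. The integral of $f$ over the annulus $r/\Lambda<|z-z_a|<\Lambda r$ tends to $0$, because $\pi_k$ shrinks this annulus to $y$. The integrals of $\kappa/4\pi$ and $\|\rho\|^2/4\pi$ over the inner disc tend to $\nu(T_y)$ and $Q(T_y)$. So the left side of (8) tends to $8\pi\langle H^0,\nu(T_y)\rangle+4\pi Q(T_y)$.

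The kernel of the double integral in (8) is uniformly bounded. It equals $1$ when both points are in the inner disc, and $0$ when both are beyond the annulus. It is $O(\Lambda^{-2})$ when there is one point of each kind. Letting $k\to\infty$ and then $\Lambda\to\infty$, we see that this term tends to $4\pi\|\nu(T_y)\|^2$.

If $y$ is off the spine, then $r/|z_a|\to0$, and the last term of (8) tends to $0$. If $y$ is on the spine, it tends to $-8\pi\langle H-H^0,\nu(T_y)\rangle-4\pi\Theta_\infty$. This proves (17).

The right side of (17) is a sum of constants attached to the leaves below $y$. Also $B=\|\varphi'\|^2-\|H_y\|^2$. Hence $\|\varphi'\|$ is a.e. constant on every open segment without branch points.

**Step 6. The measure $\nu$ is a finite sum of nonnegative atoms.** For $y\in T$ put $J_y=\{i:\alpha_i(\varphi(y))=0\}$. Fix $y$, and let $I$ be a short open segment with endpoint $y$. By (15) and (16), the measure $\varphi''=-\nu$ takes values in $\mathbb R^{J_y}$ on $I$.

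Let $\phi$ be the orthogonal projection of $\varphi$ onto $\mathbb R^{J_y}$. Then $\phi(y)=0$, and $\varphi-\phi$ is affine on $I$. So $\|\phi'\|$ equals a constant $\tau$ on $I$. Moreover, by (15),

$$\langle\phi,\phi''\rangle=-\sum d_i\alpha_i(\varphi)\nu_i=0.$$

Hence $(\|\phi\|^2)''=2\tau^2$. Since $\phi$ is Lipschitz and vanishes at $y$, we get $\|\phi\|=\tau|h-h(y)|$. A curve of speed $\tau$ whose distance from its starting point grows at rate $\tau$ is straight. So $\nu=0$ on $I$. As $y$ was arbitrary and $\operatorname{supp}\nu$ is compact, $\operatorname{supp}\nu$ is finite.

Call the leaves, the branch points and the atoms of $\nu$ *vertices*. For a vertex $v$ put $\nu_v=\nu(\{v\})\in\mathbb R^{J_v}$. We know that $\nu_v\ge0$ if $h(v)>0$.

Let $v$ be a leaf and $i\in J_v$. By (15), the upward slope of $\alpha_i(\varphi)$ at $v$ is nonpositive. By (16), this means $\alpha_i(\nu_v)\ge\alpha_i(H_v)\ge1$. Since $K_{J_v}^{-1}$ has nonnegative entries, $\nu_v\ge0$. It also follows that $\nu_v=0$ forces $J_v=\emptyset$, and then $\hat\nu(\{v\})=0$. Together with (14), this gives

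$$\nu\ge0,\qquad\nu\text{ is not concentrated at }o. \tag{18}$$

**Step 7. We have $\gamma\ne0$.** Let $x$ be a vertex that is not a leaf. By (17), the value of $B$ just above $x$ is the sum of its values on the edges just below $x$. Written out, this is

$$B_x(\nu):=\sum_{v\vee v'=x}\langle\nu_v,\nu_{v'}\rangle-2\langle H^0,\nu_x\rangle-2\sum_{v\vee o=x}\langle H-H^0,\nu_v\rangle=0, \tag{19}$$

where the first sum is over ordered pairs of vertices. As polynomials in $(\nu_v)$,

$$\sum_xh(x)B_x=\sum_{v,v'}h(v\vee v')\langle\nu_v,\nu_{v'}\rangle-2\sum_v\langle g(v),\nu_v\rangle. \tag{20}$$

For any vectors $\xi_v\in\mathbb R^{J_v}$ we have $\langle\varphi(v),\xi_v\rangle=0$. Summing over $v$ gives

$$\begin{aligned}\Big\langle\gamma,\sum_v\xi_v\Big\rangle&=\sum_v\langle g(v),\xi_v\rangle-\sum_{v,v'}h(v\vee v')\langle\xi_v,\nu_{v'}\rangle\\&=-\frac12\sum_xh(x)\,dB_x(\nu)[\xi].\end{aligned} \tag{21}$$

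Take $\xi=\nu$ in the first line, and use (19) and (20):

$$-\langle\gamma,m\rangle=\sum_v\langle g(v),\nu_v\rangle=\sum_{v,i}d_i\,\nu_{v,i}\big(h(v)+N_i\,h(v\vee o)\big).$$

Suppose $\gamma=0$, and put $\eta=\sum_vh(v\vee o)\nu_v=-\varphi(o)\ge0$. The last identity gives $\eta_i=0$ whenever $N_i>0$, and there is at least one such $i$.

Whenever $\eta_i=0$, the measure $\nu_i$ is concentrated at $o$. Its mass is $m_i>0$, so (15) gives

$$0=\alpha_i(\eta)=\sum_{j\ne i}K_{ij}\eta_j.$$

Thus $\eta_j=0$ for every neighbour $j$ of $i$. The Dynkin diagram is connected, so $\eta=0$. This contradicts (18). Hence $\gamma\ne0$.

**Step 8. The exceptional set.** Consider the real algebraic set

$$\mathcal V=\Big\{(\nu_v)\in\prod_v\mathbb R^{J_v}:\ B_x=0\text{ for every vertex }x\text{ that is not a leaf}\Big\}.$$

It depends only on $K$, $N$, the combinatorial rooted tree with its marked leaf $o$, and the sets $J_v$. It does not depend on the heights. So there are only countably many such sets.

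Partition each of them, once and for all, into finitely many smooth semialgebraic manifolds. On each manifold consider the map $(\nu_v)\mapsto\sum\nu_v\in\mathbb R^n$. By the semialgebraic Sard theorem [BCR], its critical values form a semialgebraic set of dimension less than $n$. They therefore lie in an algebraic hypersurface. Let $\mathcal E_0$ be the union of all these hypersurfaces.

Our $\nu$ lies in one of these manifolds. By (21), every tangent vector $\xi$ at $\nu$ satisfies $\langle\gamma,\sum\xi_v\rangle=0$. Since $\gamma\ne0$, the point $\nu$ is critical. Thus $m=\sum\nu_v\in\mathcal E_0$. ∎

*Example.* Let $n=1$. Take one branch point $x$ joining $o$ to $j$ other leaves, with $J_o=J_x=\emptyset$. Then (19) reads $m^2-Nm=\sum\nu_v^2$. The nonzero critical value is $m=Nj/(j-1)$. These are the exceptional fluxes found in [CKL1].

## 4. The radial shooting map

For $s\in[0,\infty)^n$, consider the radial solution of (4) with $|q_i|^2=s_ir^{2N_i}$ and $U(0)=U'(0)=0$. It exists locally, is unique, and depends continuously on $s$. If $s>0$, adding a constant to $U$ gives the radial solution with $q_i=z^{N_i}$ and $e^{-\alpha_i(U(0))}=s_i$. On the faces of the orthant, some of the exponentials are absent.

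Put $t=\log r$, $a=r^2\rho$ and $\mu=H-\frac12rU'$. Then $(a,\mu)\to(0,H)$ as $t\to-\infty$, and

$$\dot a_i=2\alpha_i(\mu)a_i,\qquad\dot\mu_i=-\tfrac12a_i+\tfrac12e^{-2t}a_i\alpha_i(a). \tag{22}$$

If $s_i=0$, then $a_i\equiv0$ and $\mu_i\equiv H_i$. Direct differentiation gives

$$\frac d{dt}\Big(\|\mu\|^2+\tfrac12\sum d_ia_i-\tfrac14e^{-2t}\|a\|^2\Big)=\tfrac12e^{-2t}\|a\|^2. \tag{23}$$

### The spectrum

Without its last term, (22) is the generalized Toda lattice. We use its Lax form, due to Flaschka, Bogoyavlensky and Kostant [Ko].

Let $\mathfrak g$ be the split real simple Lie algebra with Cartan subalgebra $\mathbb R^n$ and Chevalley generators $X_i^\pm$ satisfying

$$[x,X_i^\pm]=\pm\alpha_i(x)X_i^\pm,\qquad[X_i^+,X_j^-]=\delta_{ij}b_i.$$

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition with $X_i^+-X_i^-\in\mathfrak k$ and $b_i,\ X_i^++X_i^-\in\mathfrak p$. The invariant form extending $\langle\cdot,\cdot\rangle$ is positive on $\mathfrak p$, and $\langle X_i^+,X_i^-\rangle=d_i$.

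Each orbit in $\mathfrak p$ of the compact group $\exp(\operatorname{ad}\mathfrak k)$ meets $\mathbb R^n$ in exactly one $W$-orbit [He]. So the orbit of $L\in\mathfrak p$ meets the chamber $\{\alpha_i\le0\text{ for all }i\}$ in a single point $\operatorname{sp}L$.

The map $\operatorname{sp}$ is 1-Lipschitz. Indeed, a closest pair of points on two orbits commutes, so it can be conjugated into $\mathbb R^n$. There the distance between two $W$-orbits is attained in one chamber.

Define

$$L(a,\mu)=\mu+\tfrac12\sum\sqrt{a_i}\,(X_i^++X_i^-),\qquad S(a,\mu)=\operatorname{sp}L(a,\mu).$$

The map $S$ is continuous and has three properties.

* **(S1)** $S(0,\mu)\in W\mu$.
* **(S2)** $\|S(a,\mu)\|^2=\|\mu\|^2+\frac12\sum d_ia_i$.
* **(S3)** If $a_i=0$, then $(wS(a,\mu))_i=\mu_i$ for some $w\in W$.

The first two are immediate. For (S3), let $J=\{j:j\ne i\}$, and let $\mu^\perp$ be the component of $\mu$ orthogonal to $\mathbb R^J$. It commutes with the subalgebra generated by the $X_j^\pm$ with $j\in J$. Inside that subalgebra, conjugate $L-\mu^\perp$ into $\mathbb R^J$. This conjugates $L$ into $\mu+\mathbb R^J$, as required.

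With $P=\frac12\sum\sqrt{a_i}\,(X_i^--X_i^+)$, system (22) gives

$$\dot L=[P,L]+\tfrac12e^{-2t}\sum a_i\alpha_i(a)b_i.$$

Since $P\in\mathfrak k$, a time-dependent conjugation removes the commutator. So along solutions $S$ is locally Lipschitz, and

$$\|\dot S\|\le Ce^{-2t}\|S\|^4\quad\text{a.e.} \tag{24}$$

### The map and its degree

Let $\mathcal O$ be the set of $s\in[0,\infty)^n$ for which the solution is global and $(a,\mu)$ is bounded. Clearly $0\in\mathcal O$.

By (24), a bound $\|S(t_0)\|\le\Lambda$ at a time $t_0$ that is large in terms of $\Lambda$ implies global existence, with $\|S\|\le\Lambda+1$ afterwards. Hence $\mathcal O$ is relatively open, and

$$F(s)=\lim_{t\to\infty}S(a(t),\mu(t))$$

exists locally uniformly on $\mathcal O$. In particular, $F$ is continuous up to the faces.

For $s\in\mathcal O$, the second equation in (22) gives $\int a_i\,dt<\infty$. Hence $a\to0$ and $\mu\to\mu_\infty\in WF(s)$. If $s>0$, then $a>0$, and the first equation forces $\alpha_i(\mu_\infty)\le0$ for all $i$. In that case $F(s)=\mu_\infty$.

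For $m\in\mathcal A$ we have $\alpha_i(H-m)=1-\beta_i<0$. So $a$ decays exponentially when $\mu_\infty=H-m$. Therefore

$$\text{radial solutions with flux }m\ \longleftrightarrow\ \{s\in\mathcal O:\ s>0,\ F(s)=H-m\}. \tag{25}$$

**Lemma 6.** For each $\Lambda$, the set $\{s\in\mathcal O:\|F(s)\|\le\Lambda\}$ is compact.

*Proof.* By (23), $\frac1{4\pi}\int\|\rho\|^2=\|F(s)\|^2-\|H\|^2\le\Lambda^2$. Also $\int\kappa=4\pi(H-\mu_\infty)$ is bounded. So (6) bounds $\int f=2\pi\int\sum a_i\,dt$.

Lemma 3 applies, since $\rho=e^{-2t}a\to0$. It follows that $\int|\kappa|$ is bounded, and hence so is $\mu$. Then $|\dot a_i|\le Ca_i$, so $a$ is bounded too. All these bounds are uniform in $s$ and $t$.

Since $|\Delta U|\le C$, the value $U(1)$ is bounded. Hence so is $s_i=\rho_i(1)e^{\alpha_i(U(1))}$. By continuous dependence, the bounds on $(a,\mu)$ pass to any limit of such $s$, so the limit lies in $\mathcal O$. Continuity of $F$ finishes the proof. ∎

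Fix $m\in\mathcal A$ on no wall. Put $y=H-m$, choose $\Lambda>\max(\|H\|,\|y\|)$, and let

$$\Omega=\{s\in\mathcal O:\|F(s)\|<\Lambda\},\qquad\Omega^+=\Omega\cap(0,\infty)^n.$$

**Proposition 7.** The Brouwer degree of $F$ is

$$\deg(F,\Omega^+,y)=(-1)^nD(m)=\sum_{w:\ wy>H}\det w. \tag{26}$$

*Proof.* The set $\Omega$ is a relative neighbourhood of $0$ in $[0,\infty)^n$. By Lemma 6, $\overline\Omega$ is a compact subset of $\mathcal O$. Its relative boundary $\Gamma$ does not contain $0$, and $\|F\|=\Lambda$ on $\Gamma$.

Call a continuous map $(a,\mu):\overline\Omega\to[0,\infty)^n\times\mathbb R^n$ *admissible* if

1. $a_i=0$ and $\mu_i=H_i$ wherever $s_i=0$;
2. $\|\mu\|^2+\frac12\sum d_ia_i>\|y\|^2$ on $\Gamma$.

For an admissible map, $S(a,\mu)\ne y$ on $\partial\Omega^+$. On $\Gamma$ this follows from (S2). On the face $s_i=0$, equality and (S3) would give $(w\star m)_i=0$ for some $w$, which is excluded.

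The same two reasons show that $F\ne y$ on $\partial\Omega^+$. For large $t$, the solution $(a^t,\mu^t)$ at time $t$ is admissible as a function of $s$. By uniform convergence, $S(a^t,\mu^t)$ then has the same degree as $F$.

Choose a sign and a large constant $A$. Follow the three linear homotopies

$$(a^t,\mu^t)\ \to\ (a^t+As,\ \mu^t)\ \to\ (As,\ H\mp As)\ \to\ (0,\ H\mp As).$$

Condition 1 holds throughout. Condition 2 holds on the first segment because $a$ increases. It holds on the second because $a\ge As$, and on the third because $\|H\mp As\|>\|y\|$ on $\Gamma$.

It remains to find the degree of $s\mapsto\operatorname{sp}(H\mp As)$. The preimages of $y$ are the points $s=\pm(w\star m)/A$. They are distinct, because $y$ is interior to the chamber. For large $A$, such a point lies in $\Omega^+$ exactly when $\pm(w\star m)>0$. Near it the map is $s\mapsto w^{-1}(H\mp As)$, whose Jacobian has sign $(\mp1)^n\det w$. The two choices of sign give the two expressions in (26). ∎

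Theorem 1(a) follows from (25) and Proposition 7.

## 5. Proof of Theorem 1(b)

**The fixed point problem.** Let $\omega=\Delta\lambda=4(1+|z|^2)^{-2}$. Then $\Delta_S=\omega^{-1}\Delta$ is the round Laplacian on $S^2=\mathbb C\cup\{\infty\}$. Write $U=m\lambda+\psi$ with $\psi\in\mathcal X=C(S^2,\mathbb R^n)$, and define

$$\mathcal T(\psi)=(1-\Delta_S)^{-1}\big(\psi+m-\kappa/\omega\big),$$

where $\kappa$ is given by (4).

We have $\kappa/\omega=O\big((1+|z|)^{4-2\min\beta_i}\big)$. Since $\beta_i>1$, this lies in $L^b(S^2)$ for some $b>1$, locally uniformly in $m\in\mathcal A$. The embedding $W^{2,b}(S^2)\subset C(S^2)$ is compact. So $\mathcal T$ is completely continuous, jointly in $\psi$, $m$ and the vortex points. It is also smooth in $(\psi,m)$. By (5), its fixed points are exactly the solutions with flux $m$.

Let $\mathcal E$ be the union of $\mathcal E_0$ and the walls, and let $m\in\mathcal A\setminus\mathcal E$. By Proposition 5, one open ball $\mathcal B\subset\mathcal X$ centred at $0$ contains all fixed points, for all fluxes near $m$ and all configurations $(\tau p_{is})$ with $0\le\tau\le1$. This proves compactness.

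The degree in the theorem is $\deg(I-\mathcal T,\mathcal B,0)$. It is constant for fluxes near $m$. By homotopy invariance, we may compute it with all vortices at the origin.

**Reduction to radial functions.** Now $\mathcal T$ commutes with rotations about the origin. The degree of a circle-equivariant compact perturbation of the identity equals the degree of its restriction to the fixed subspace [IMV].

In our setting this can be seen as follows. Convolution with polynomial zonal kernels reduces the claim to a finite-dimensional invariant subspace. For every large prime $p$, the subgroup $\mathbb Z_p$ has the same fixed vectors there as the circle. The classical congruence for $\mathbb Z_p$-equivariant maps shows that the two degrees agree modulo every such $p$, so they are equal.

We may therefore work in the space $\mathcal X_{rad}$ of radial functions.

**Comparison with the shooting map.** On $\mathcal X_{rad}\times\mathcal A$ define

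$$\mathcal G(\psi,m)=(\psi-\mathcal T\psi,\ \psi(0)),\qquad\mathcal H(\psi,m)=(\psi-\mathcal T\psi,\ m).$$

Their derivatives are compact perturbations of the identity. At a solution, with $\dot U=\dot m\lambda+\dot\psi$ and $E(r)=\partial\kappa/\partial U$,

$$D\mathcal G(\dot\psi,\dot m)=\Big(\dot\psi-(1-\Delta_S)^{-1}\big(\dot\psi+\dot m-\omega^{-1}E\dot U\big),\ \dot U(0)\Big).$$

An element of the kernel gives a regular radial solution of $\Delta\dot U=E\dot U$ with $\dot U(0)=0$. Hence $\dot U=0$. Since $\lambda$ is unbounded, $\dot m=0$ and $\dot\psi=0$. The same argument applies with $\tau E$ in place of $E$, for $0\le\tau\le1$. Thus $D\mathcal G$ is invertible, and its index $\iota=\pm1$ is the same at every solution.

By the inverse function theorem, the flux $m=H-F(s)$ is a smooth function of $U(0)$ near each solution. By Sard's theorem we may move $m$ slightly so that $H-m$ is a regular value of $F$ on $\Omega^+$. This changes neither the degree nor $D(m)$.

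At each solution, $D\mathcal H\circ D\mathcal G^{-1}$ is block triangular, with diagonal blocks $I$ and $\partial m/\partial U(0)$. Likewise $D\mathcal H$ is block triangular, with diagonal blocks $I-D_\psi\mathcal T$ and $I$. The index of the solution is therefore

$$\iota\cdot\operatorname{sign}\det\big(\partial m/\partial U(0)\big).$$

The change of variables $s_i=e^{-\alpha_i(U(0))}$ has a Jacobian of constant sign. Summing over the solutions and using (25) and (26), we get

$$\deg(I-\mathcal T,\mathcal B,0)=\pm\deg(F,\Omega^+,H-m)=\pm D(m).\qquad∎$$

## 6. Proof of Corollary 2

Put $G(x)=\sum_{w:\,wx>H}\det w$. Then $G(wx)=\det w\cdot G(x)$. By (26), $|D(m)|=|G(H-m)|$ for $m\in\mathcal A$ off the walls.

**The polyhedron.** Define $i^*$ by $w_0b_i=-b_{i^*}$. At $m=M$ we have $\beta_i-1=N_{i^*}+1>0$. So $M+\eta\in\mathcal P$ for all small vectors $\eta>0$.

Let $m\in\mathcal P$ and $x=w_0(H-m)$. Then $(x-H)_{i^*}=m_i-M_i$ and $\alpha_{i^*}(x)=\beta_i-1>0$. The definition of $\mathcal P$ becomes

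$$x_j-\alpha_j(x)<H_j<x_j\quad\text{for all }j.$$

The coordinate function $x\mapsto x_j$ is the $j$-th fundamental weight. Every other weight in its $W$-orbit is obtained from it by subtracting $\alpha_j$ and a nonnegative combination of simple roots. So for each $w$ and $j$, either $(wx)_j=x_j>H_j$ or $(wx)_j\le x_j-\alpha_j(x)<H_j$. If $w\ne1$, the second case occurs for some $j$. Hence $m$ lies on no wall, and $G(x)=1$.

**Unboundedness.** For $n=1$, the set $\mathcal P$ is a half-line. Let $n\ge2$. The function $G$ is a signed sum of the indicators of the simplicial cones $C_w=\{x:wx>H\}$.

Take $x^0=H+\tau b_1$ with $\tau$ large. It lies on an edge of $C_1$, and on no edge of any other $C_w$. Indeed, such an edge would have to lie in the line $H+\mathbb Rb_1$. The only points of $WH$ on this line are $H$ and $\sigma_1H$, and the edge of $C_{\sigma_1}$ on it has direction $-b_1$.

So for $w\neq1$, the indicator of $C_w$ is invariant near $x^0$ in some direction $\xi_w\notin\mathbb Rb_1$. Near $x^0$, the operator $\partial_2\cdots\partial_n\prod_{w\ne1}\partial_{\xi_w}$ annihilates all these indicators. It sends the indicator of $C_1$ to a nonzero transverse derivative of the line measure on its edge. Hence $G\ne0$ on a set of positive measure near $x^0$.

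Move a generic point of this set by $W$ into the chamber $\{\alpha_i<0\}$, and write the result as $H-m$. Then $m\in\mathcal A$ lies on no wall, $D(m)\ne0$, and $\|m\|\to\infty$ as $\tau\to\infty$.

The existence statements now follow from Theorem 1, since $\mathcal E$ has measure zero. ∎
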